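\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\field}{{\bf k}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
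\DeclareMathOperator{\ini}{in}

\title{Multiplicity bounds via orders of syzygies\\ and mixed multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lower bound in the multiplicity conjecture of Herzog, Huneke, and
Srinivasan, now a theorem of Eisenbud and Schreyer, is strengthened in two ways.
It is shown to hold without a grading, for all Cohen-Macaulay modules over any
regular local ring. It is also shown to be one member of a family of
inequalities involving mixed multiplicities. For face rings, other members of
the family can be larger by a power of the number of vertices. The family
includes the refinement of Lech's inequality conjectured by Ananthnarayan and
Validashti, which therefore holds in every dimension. The upper bound is
extended to non-homogeneous polynomial ideals. The lower bounds are proved by
placing the Eisenbud--Schreyer bundles on a blow-up with one extra variable.
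\end{abstract}

\section{Introduction}
This paper strengthens the lower bound of the multiplicity conjecture and frees
both of its bounds from the grading.

Let $I$ be a homogeneous ideal of codimension $c$ in $S=\field[x_1,\ldots,x_n]$.
The {\bf minimal and maximal shifts} $m_i$ and $M_i$ are the least and the
greatest degree of a generator of the $i$-th module in the minimal free
resolution of $S/I$. The multiplicity conjecture \cite{HS} is now the following
theorem.

\begin{theorem}[\cite{ES,BS12}]\label{graded}
One has $e(S/I)\le M_1\cdots M_c/c!$. If $S/I$ is Cohen-Macaulay, then also
$e(S/I)\ge m_1\cdots m_c/c!$.
\end{theorem}

The conjecture grew out of the Huneke--Miller formula for pure resolutions
\cite{HM}. Novik and Swartz \cite{NS} proved it for the face rings of matroid
complexes, of complexes of dimension at most two, and of Gorenstein complexes of
dimension at most four. They also obtained the lower bound for complexes with
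suitable CM-connectivity sequences. Boij and S\"oderberg \cite{BS08} reduced the
Cohen-Macaulay case to conjectures on Betti tables, which Eisenbud and Schreyer
\cite{ES} proved, and the general upper bound followed in \cite{BS12}. Iyengar,
Ma, and Walker \cite{IMW} carried the theory over to other standard graded
rings. All of this work requires a grading.

From now on $(R,\m)$ is a regular local ring of dimension $n$ with residue field
$\field$. It need not contain a field. We write $\ell$ for length and set
$\m^j=R$ for $j\le0$. Let $N\neq0$ be a finitely generated Cohen-Macaulay (CM)
$R$-module of codimension $c\ge1$, with minimal free resolution
$$
0\to F_c\xrightarrow{\partial_c}\cdots\xrightarrow{\partial_2}
F_1\xrightarrow{\partial_1}F_0\to N\to0,\qquad \beta_0=\rank F_0 .
$$
Choose any bases of the $F_i$. A {\bf path} of length $i$ is a sequence of basis
elements $u_0\in F_0,\ldots,u_i\in F_i$ in which each $u_{h-1}$ has a nonzero
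coefficient in $\partial u_h$. Its {\bf value} is the product of these $i$
coefficients. Define $m_i$ to be the least $\m$-adic order of the value of a path
of length $i$. Then $0<m_1<\cdots<m_c$. For $S/I$ with homogeneous bases,
localized at the origin, these numbers are the minimal shifts.

The {\bf mixed multiplicities} $e_i(J)$ of an $\m$-primary ideal $J$ are defined
as follows \cite[Chapter~17]{SH}. For $q,j\gg0$ the length of $R/J^q\m^j$ is a
polynomial in $q$ and $j$, and its part of top degree is
\begin{equation}\label{bhatt}
\sum_{i=0}^n\frac{e_i(J)}{i!\,(n-i)!}\,q^ij^{n-i}.
\end{equation}
If $\field$ is infinite and $i\ge1$, then $e_i(J)$ is the multiplicity of $J$
modulo $n-i$ general elements of $\m$. For example, $e_i(\m^t)=t^i$.

Our bounds are indexed by the following data.

\begin{definition}\label{admissible}
Let $J$ be $\m$-primary, and let $r=(r_1,\ldots,r_c)$ be integers with
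$0=r_1\le r_2\le\cdots\le r_c$. The pair $(J,r)$ is {\bf admissible} for $N$ if
there are bases of $F_1,\ldots,F_c$ and an integer {\bf weight} $w(u)$ for each
basis element $u$ such that
\begin{enumerate}
\item $w(u)\ge r_i$ for $u\in F_i$;
\item for $i\ge2$ and $v\in F_i$, the coefficient of $u\in F_{i-1}$ in
$\partial v$ lies in $\m^{w(v)-w(u)}$;
\item $\partial u\in J\m^{w(u)}F_0$ for $u\in F_1$.
\end{enumerate}
\end{definition}

Let $\Phi(J,r)$ be the number obtained by expanding $\prod_{i=1}^c(T+r_i)$ and
replacing each $T^i$ by $e_i(J)$. In terms of elementary symmetric polynomials,
$$
\Phi(J,r)=\sum_{i=1}^c\sigma_{c-i}(r)\,e_i(J).
$$

\begin{theorem}\label{main}
Let $N$ be a CM module of codimension $c$ over a regular local ring. Then every
admissible pair $(J,r)$ satisfies
$$
e(N)\ \ge\ \beta_0\,\Phi(J,r)/c! .
$$
\end{theorem}

Different pairs give the following results.
\begin{itemize}
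\item The bound $e(N)\ge\beta_0\,m_1\cdots m_c/c!$ holds with no grading and in
every characteristic (Corollary~\ref{threshold}). It contains the lower bound of
Theorem~\ref{graded}, and it can exceed what that theorem gives for the tangent
cone.
\item For homogeneous ideals, and in particular for face rings, the lower bound
of Theorem~\ref{graded} is the first in a sequence of bounds. In
Example~\ref{face} it has order $n$, while a later one has the correct order
$n^d$.
\item The refinement of Lech's inequality \cite{Lech} conjectured by
Ananthnarayan and Validashti holds in every Noetherian local ring
(Corollary~\ref{stirling}). Huneke, Smirnov, and Validashti \cite{HSV} had proved
it in dimension at most three.
\end{itemize}

The proof of Theorem~\ref{main} reduces to the case $n=c$ and has two
ingredients. Both concern a colength $\lambda(J,r)$, defined in Section~2, which
does not depend on $N$. The first ingredient is homological.

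\begin{theorem}\label{homological}
If $n=c$ and $(J,r)$ is admissible for $N$, then
$c!\,\ell(N)\ge\beta_0\,\lambda(J,r)$.
\end{theorem}

The second comes from counting lattice points.

\begin{theorem}\label{counting}
Suppose that $n=c$, $0=r_1\le\cdots\le r_c$, and $\m^t\subseteq J\subseteq\m$.
Put $D=t+r_c+c+2$. Then $\lambda(J,r)\ge\Phi(J,r)-2c^2D^{c-1}$.
\end{theorem}

Together these give Theorem~\ref{main} up to an error term, which we remove by
adjoining roots of parameters.

The closest earlier result without a grading is the estimate at the center of
OpenAI's proof of Lech's conjecture \cite[Section~2]{OAI}. That estimate holds
over much more general rings. In our setting it says that if $n=c$ and all
entries of all the $\partial_i$ lie in $\m^s$, then
$$
\ell(N)\ge s^c\Bigl(\beta_0-\frac{A_c}{s}\sum_i\rank F_i\Bigr)
$$
for a constant $A_c$. Over regular rings, Theorem~\ref{main} removes this error
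term, allows arbitrary shifts, and brings in the ideal $J$. The idea of pulling a
complex back to a blow-up and tensoring it with the bundles of \cite{ES} appears
in \cite{OAI}, as does the use of roots of parameters. Here we blow up $R[z]$
instead of $R$, and we bound a module of relations instead of an Euler
characteristic. Two further preliminary drafts on Lech's conjecture are cited in
\cite{KC}; we have not seen them. The counting argument follows the method of
Newton--Okounkov bodies \cite{Kh,KK}.

The sections are arranged as follows. Section~2 proves
Theorem~\ref{homological}, and Section~3 proves Theorems~\ref{counting}
and~\ref{main}. Section~4 derives the applications listed above. Section~5
treats a case of equality and extends the upper bound of Theorem~\ref{graded} to
non-homogeneous ideals.

\section{Lower bounds and the blow-up}
The aim of this section is to define $\lambda(J,r)$ and prove
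Theorem~\ref{homological}. We first recall the bundles of
\cite[Theorem~6.1]{ES}.

Give the $i$-th factor of $(\PP^1_\ZZ)^c$ coordinates $(s_i:s_i')$, and write
$$
\prod_{i=1}^c(s_i+s_i'T)=X_0+X_1T+\cdots+X_cT^c .
$$
The forms $X_j$ define a finite map $\pi:(\PP^1_\ZZ)^c\to\PP^c_\ZZ$ of degree
$c!$. It is flat because both schemes are regular. For $r\in\ZZ^c$ let
$\cE_r=\pi_*\cO(r_1,\ldots,r_c)$. This is a vector bundle of rank $c!$, and its
formation commutes with base change.

\begin{lemma}\label{bundles}
The following hold on $\PP^c_\field$.
\begin{enumerate}
\item The monomials $\prod_i s_i^{\alpha_i}(s_i')^{r_i+j-\alpha_i}$ with
$0\le\alpha_i\le r_i+j$ form a basis of $H^0(\cE_r(j))$, and
$\chi(\cE_r(j))=\prod_i(r_i+j+1)$.
\item If $H^h(\cE_r(j))\ne0$, then none of the numbers $r_i+j$ equals $-1$, and
exactly $h$ of them are negative.
\item If all $r_i\ge0$ and $j\ge c$, then
$H^0(\cE_r(j+1))=\sum_hX_hH^0(\cE_r(j))$.
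\end{enumerate}
\end{lemma}
\begin{proof}
Since $\cE_r(j)=\pi_*\cO(r_1+j,\ldots,r_c+j)$, the K\"unneth formula gives the
first two parts. If all $r_i\ge0$, then $\cE_r$ is $c$-regular by Part~2, and
Part~3 follows.
\end{proof}

For the rest of the section assume $n=c$ and $\m=(x_1,\ldots,x_c)$. Let $B=R[z]$
and $\n=(z,x_1,\ldots,x_c)$. Let $Y\subset\PP^c_B$ be the blow-up of $\Spec B$ at
$\n$, with $(X_0:\cdots:X_c)=(z:x_1:\cdots:x_c)$. Its exceptional divisor is
$E=\PP^c_\field$, and $\cO_Y(1)=\n\cO_Y=\cO_Y(-E)$. Set
$U=Y-E=\Spec B-\{\n\}$.

Write $\cV=\cV_r$ for the pullback of $\cE_r$ to $Y$. The sheaves
$\cV(j)=\cV(-jE)$ decrease as $j$ grows, they all agree on $U$, and
$\cV(j)/\cV(j+1)=\cE_r(j)|_E$. Put
$$
P_j=\Gamma(Y,\cV(j)),\qquad P=P_0,\qquad K=\Gamma(Y,J\cV)\subseteq P .
$$
These are finitely generated $B$-modules. The monomials of Lemma~\ref{bundles}
are defined over $\ZZ$, so they lift to $Y$. Hence
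\begin{equation}\label{layers}
P_j/P_{j+1}=H^0(\PP^c_\field,\cE_r(j)).
\end{equation}
We define
$$
\lambda(J,r)=\ell\bigl(P/(K+zP)\bigr).
$$
This length is finite because $JP\subseteq K$.

\begin{proof}[Proof of Theorem \ref{homological}]
Let $Z=\partial F_1\subset F_0$. The main step is to show that, inside
$\Gamma(U,F_0\otimes_R\cV)$,
\begin{equation}\label{relations}
\Gamma(U,Z\otimes_R\cV)\subseteq F_0\otimes_RK .
\end{equation}

For $1\le i\le c$ let $\cF_i=\bigoplus_u\cV(-w(u))$, where $u$ runs over the
basis of $F_i$. Place $\cF_i$ in cohomological degree $1-i$. By condition~2 of
Definition~\ref{admissible}, the matrices $\partial_2,\ldots,\partial_c$ make
$\cF$ a complex on $Y$. By condition~3, $\partial_1$ defines a map of complexes
$\cF\to F_0\otimes J\cV$, with the target in degree $0$.

Since $U$ is flat over $R$, the complex $\cF|_U$ resolves $Z\otimes\cV|_U$.
Since $U$ is the complement of the Cartier divisor $E$, we get
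$$
\Gamma(U,Z\otimes\cV)=\HH^0(U,\cF)=\varinjlim_j\HH^0(Y,\cF(-j)).
$$
Fix $j\ge1$. In degree $1-i$ the quotient $\cF(-j)/\cF(-j+1)$ is a sum of bundles
$\cE_r(-w(u)-j)$ on $E$ with $w(u)\ge r_i$. The numbers $r_h-w(u)-j$ are negative
for all $h\le i$, so these bundles have no $H^{i-1}$ by Lemma~\ref{bundles}. Thus
the quotient complex has $\HH^0=0$, and
$\HH^0(Y,\cF(-j+1))\to\HH^0(Y,\cF(-j))$ is onto. It follows that $\HH^0(Y,\cF)$
maps onto $\Gamma(U,Z\otimes\cV)$. As a map to $\Gamma(U,F_0\otimes\cV)$, this
map factors through $\Gamma(Y,F_0\otimes J\cV)$. This proves (\ref{relations}).

The sheaf $N\otimes_R\cV|_U$ is supported where $z$ is invertible, so its module
of sections is $N\otimes_RP[1/z]$. Let $Q$ be the image of
$$
F_0\otimes P\longrightarrow N\otimes_RP[1/z].
$$
By (\ref{relations}) the kernel of this map lies in $F_0\otimes K$. Therefore
$Q/zQ$ maps onto $F_0\otimes P/(K+zP)$, which has length $\beta_0\lambda(J,r)$.

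It remains to compute $\ell(Q/zQ)$. The finitely generated $B$-module $Q$ is
supported on the line $\Spec B/\m B=\Spec\field[z]$, and $z$ is a nonzerodivisor
on it. Also $Q[1/z]=N\otimes_RP[1/z]$, and $P[1/z]$ is projective of rank $c!$
over $B[1/z]$. The associativity formula for multiplicities now gives
$\ell(Q/zQ)=\ell(Q_{\m B})=c!\,\ell(N)$.
\end{proof}

\begin{remark}
For $J=\m^t$ this already gives $c!\,\ell(N)\ge\beta_0\Phi(J,r)$. In that case
$K\subseteq P_t$, and $(zP+P_t)/P_t$ is a quotient of $P/P_{t-1}$. So by
(\ref{layers}),
$$
\lambda(\m^t,r)\ge\ell(P_{t-1}/P_t)=\prod_i(t+r_i)=\Phi(\m^t,r).
$$
\end{remark}

\section{Mixed multiplicities}
Here we prove Theorems~\ref{counting} and~\ref{main}. We keep the notation of
Section~2, with $0=r_1\le\cdots\le r_c$, and begin with an asymptotic form of
Theorem~\ref{counting}.

\begin{lemma}\label{asymptotic}
For fixed $J$ and $r$ and for $q\to\infty$,
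$$
\lambda(J^q,qr)\ge\Phi(J,r)\,q^c-O(q^{c-1}).
$$
\end{lemma}
\begin{proof}
Let $Y_0\subset Y$ be the divisor $X_0=0$. The function $z$ vanishes on it, and
it is the blow-up of $\Spec R$ at $\m$. Put $\cW_q=\cV_{qr}|_{Y_0}$. Serre
vanishing, Lemma~\ref{bundles}, and descending induction on $j$ show that
$H^h(Y,\cV_{qr}(j))=0$ for $h\ge1$ and $j\ge-1$. From the sequence
$$
0\to\cV_{qr}(-1)\xrightarrow{X_0}\cV_{qr}\to\cW_q\to0
$$
we see that $\cW_q$ has no higher cohomology and that all its sections lift to
$Y$. Hence
\begin{equation}\label{euler}
\lambda(J^q,qr)\ge\ell\left(\frac{\Gamma(\cW_q)}{\Gamma(J^q\cW_q)}\right)
=\chi(\cW_q/J^q\cW_q)+\sum_{h\ge1}(-1)^h\,\ell\bigl(H^h(J^q\cW_q)\bigr).
\end{equation}

We first show that the last sum is $O(q^{c-1})$. Let $Y_1$ be the blow-up of
$Y_0$ along $J\cO_{Y_0}$, and let $V=Y_1\times_{\PP^c}(\PP^1)^c$. The line bundle
$\cL=J\cO_V\otimes\cO(r)$ is globally generated, so it is the pullback of
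$\cO(1)$ under a proper map $\phi:V\to\PP^a_R$. For $q\gg0$ the derived
pushforward of $J^q\cO_{Y_1}$ to $Y_0$ is $J^q\cO_{Y_0}$. The projection formula
and Serre vanishing then give
$$
H^h(Y_0,J^q\cW_q)=H^h(V,\cL^q)=H^0\bigl((R^h\phi_*\cO_V)(q)\bigr)
\qquad(q\gg0).
$$
Over the punctured spectrum of $R$ the scheme $V$ is finite, and so is $\phi$.
Thus for $h\ge1$ the sheaf $R^h\phi_*\cO_V$ is supported on the image of the
closed fiber of $V$. That fiber has dimension at most $c-1$, which gives the
bound.

We next compute the Euler characteristic in (\ref{euler}). Filter
$\cO_{Y_0}/J^q\cO_{Y_0}$ by powers of $\m$, and let $\cS_q$ be the direct sum of
the layers. This is a coherent sheaf on $\PP^c_\field$, and
$\chi(\cW_q/J^q\cW_q)=\chi(\cE_{qr}\otimes\cS_q)$. For $j\gg0$ we have
$\chi(\cS_q(j))=\ell(\m^j/J^q\m^j)$. By (\ref{bhatt}), for $q\gg0$,
$$
\chi(\cS_q(j))=\sum_{i=1}^c\gamma_i(q)\binom{j+c-i}{c-i},\qquad
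\gamma_i(q)=\frac{e_i(J)}{i!}\,q^i+O(q^{i-1}).
$$
A class in the Grothendieck group of $\PP^c_\field$ is determined by its Hilbert
polynomial, so $[\cS_q]=\sum_i\gamma_i(q)[\cO_{\PP^{c-i}}]$. The number
$\chi(\cE_{qr}|_{\PP^{c-i}})$ is the $i$-th backward difference of
$\prod_h(qr_h+j+1)$ at $j=0$. It equals
$i!\,\sigma_{c-i}(r)q^{c-i}+O(q^{c-i-1})$. Multiplying by $\gamma_i(q)$ and
summing over $i$ gives
$\chi(\cE_{qr}\otimes\cS_q)=\Phi(J,r)q^c+O(q^{c-1})$.
\end{proof}

To pass from large $q$ to $q=1$ we use a theorem of Khovanskii. For a finite set
$\Sigma$, write $q*\Sigma$ for the set of sums of $q$ elements of $\Sigma$, with
repetition allowed.

\begin{theorem}[\cite{Kh}]\label{sumset}
If $\Sigma\subset\ZZ^c$ is finite and its differences generate $\ZZ^c$, then
$|q*\Sigma|/q^c\to\vol(\conv\Sigma)$ as $q\to\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{counting}]
Let $P^{(q)}$, $P^{(q)}_j$, and $K^{(q)}$ be the modules attached to $(J^q,qr)$,
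and put $L^{(q)}=K^{(q)}+zP^{(q)}$. Elements of $P^{(q)}$ are sections of the
line bundle $\cO(qr)$ on $Y\times_{\PP^c}(\PP^1)^c$, so they can be multiplied.
A product of $q$ elements of $L^{(1)}$ lies in $L^{(q)}$.

For $0\ne f\in P^{(q)}$, let $j$ be maximal with $f\in P_j^{(q)}$. By
(\ref{layers}), the class of $f$ modulo $P^{(q)}_{j+1}$ is a nonzero form in
$\field[s,s']$. Let $\alpha$ be the lexicographically largest exponent of $s$ in
this form, and set $\ini(f)=(j,\alpha)$. Then $\ini(fg)=\ini(f)+\ini(g)$, and
$\ini(f)$ lies in
$$
\Omega_q=\{(j,\alpha)\in\ZZ^{c+1}:\ j\ge0,\ \ 0\le\alpha_h\le qr_h+j
\mbox{ for all }h\}.
$$
We have $\n^{qt}P^{(q)}\subseteq L^{(q)}$, and $P^{(q)}_{j+1}=\n P^{(q)}_j$ for
$j\gg0$. So $L^{(q)}$ contains $P_j^{(q)}$ for $j\gg0$. Counting leading
monomials in each layer gives
$$
\lambda(J^q,qr)=|\Omega_q-\ini(L^{(q)})| .
$$

Two kinds of points of $\Omega_q$ always lie in $\ini(L^{(q)})$. First, suppose
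all $\alpha_h\ge1$. Then $j\ge1$ because $r_1=0$, and the point comes from
$zP^{(q)}$ because $z$ acts on the layers as $X_0=s_1\cdots s_c$. Second, if
$j\ge qt+c$, then the point comes from $\n^{qt}P^{(q)}$ by Part~3 of
Lemma~\ref{bundles}.

Put $\tau=t+c+1$. For $1\le i\le c$ consider the $c$-dimensional polytope
$$
\Pi_i=\{(j,\alpha)\in\mathbb R^{c+1}:\ 0\le j\le\tau,\ \ \alpha_i=0,\ \
0\le\alpha_h\le r_h+j\mbox{ for }h\ne i\}.
$$
After dropping the coordinate $\alpha_i$, it lies in the cube $[0,D-1]^c$. Let
$\Sigma_i=\Pi_i\cap\ini(L^{(1)})$. This set contains every lattice point of
$\Pi_i$ with $j\ge\tau-1$, so its differences generate $\ZZ^c$.

Every point of $\Omega_q-\ini(L^{(q)})$ lies in some dilate $q\Pi_i$, by the two
observations above. Also $q*\Sigma_i\subseteq q\Pi_i\cap\ini(L^{(q)})$. Thus
$$
\lambda(J^q,qr)\le\sum_{i=1}^c\bigl(|q\Pi_i\cap\ZZ^c|-|q*\Sigma_i|\bigr).
$$
Divide by $q^c$ and apply Lemma~\ref{asymptotic} and Theorem~\ref{sumset} to get
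\begin{equation}\label{volumes}
\Phi(J,r)\le\sum_{i=1}^c\bigl(\vol\Pi_i-\vol(\conv\Sigma_i)\bigr).
\end{equation}

We now replace the volumes by numbers of lattice points. We have
\begin{gather*}
\vol\Pi_i=\int_0^\tau\prod_{h\ne i}(r_h+j)\,dj\le|\Pi_i\cap\ZZ^c|,\\
|\Sigma_i|\le\vol\bigl(\conv\Sigma_i+[0,1]^c\bigr)
\le\vol(\conv\Sigma_i)+cD^{c-1}.
\end{gather*}
For the last inequality, add the $c$ unit segments one at a time. Each increases
the volume by that of a coordinate projection, which is at most $D^{c-1}$.

The lattice points of $\Pi_i-\Sigma_i$ lie in $\Omega_1-\ini(L^{(1)})$, and two
different $\Pi_i$ share at most $D^{c-1}$ lattice points. So the right side of
(\ref{volumes}) is at most $\lambda(J,r)+\bigl(\binom c2+c^2\bigr)D^{c-1}$, and
the theorem follows.
\end{proof}

With both ingredients available, we can finish the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}]
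Replacing $R$ by $R[T]_{\m R[T]}$, we may assume that $\field$ is infinite.
Factor out $n-c$ general elements of $\m$. The ring stays regular, $F$ stays a
minimal resolution, and the pair stays admissible. The numbers $e(N)$ and
$e_1(J),\ldots,e_c(J)$ do not change. So we may assume that $n=c$ and
$e(N)=\ell(N)$. Choose $t$ with $\m^t\subseteq J$.

For an integer $p\ge1$ let
$$
R'=R[y_1,\ldots,y_c]/(y_1^p-x_1,\ldots,y_c^p-x_c).
$$
This is a regular local ring with maximal ideal $\m'=(y_1,\ldots,y_c)$ and
residue field $\field$. It is free of rank $p^c$ over $R$. The module
$N'=N\otimes R'$ has length $p^c\ell(N)$ and minimal resolution $F\otimes R'$.
The weights $pw(u)$ show that $(JR',pr)$ is admissible for $N'$.

The ideal $\m R'$ is a reduction of $(\m')^p$, and mixed multiplicities do not
change on passing to a reduction. Hence $p^{c-i}e_i(JR')=p^ce_i(J)$, and so
$\Phi(JR',pr)=p^c\Phi(J,r)$. Finally, $(\m')^{pct}\subseteq JR'$, so the number
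$D$ attached to the new pair is $O(p)$. Theorems~\ref{homological}
and~\ref{counting} give
$$
c!\,p^c\ell(N)\ge\beta_0\bigl(p^c\Phi(J,r)-O(p^{c-1})\bigr).
$$
Divide by $p^c$ and let $p\to\infty$.
\end{proof}

\section{Local rings and face rings}
We now apply Theorem~\ref{main} to specific admissible pairs. Let $I$ be the
ideal generated by the entries of $\partial_1$, so that $N=R/I$ when $N$ is
cyclic.

\begin{corollary}\label{threshold}
Let $N$ be a CM module of codimension $c$ over a regular local ring. For an
integer $t\ge m_1$ put $r_i=\max\{m_i-t,\,i-1\}$. Then
\begin{equation}\label{family}
e(N)\ge\frac{\beta_0}{c!}\sum_{i=1}^c\sigma_{c-i}(r)\,e_i(I+\m^t).
\end{equation}
For $t=m_1$ this reads $e(N)\ge\beta_0\,m_1\cdots m_c/c!$.
\end{corollary}
\begin{proof}
Every basis element $u$ is the end of a path, since the matrices of a minimal
resolution have no zero column. Let $\mu(u)$ be the least order of the value of
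such a path. For $u\in F_i$ set $w(u)=\max\{\mu(u)-t,\,i-1\}$. Then
$w(u)\ge r_i$. A nonzero coefficient of $u$ in $\partial v$ has order at least
$\max\{\mu(v)-\mu(u),1\}$, which is at least $w(v)-w(u)$. For $u\in F_1$, either
$w(u)=0$ and $\partial u\in IF_0$, or $w(u)=\mu(u)-t>0$ and
$\partial u\in\m^t\m^{w(u)}F_0$. So $(I+\m^t,r)$ is admissible. If $t=m_1$, then
$I+\m^t=\m^{m_1}$ and $r_i=m_i-m_1$.
\end{proof}

\begin{remark}
The bound for $t=m_1$ is attained for every sequence $m_1<\cdots<m_c$, by the
modules with pure resolutions constructed in \cite{ES}. It can be larger than the
graded bound for the tangent cone. The ideal
$(x^a,\,x^{a-1}y+y^{a+1})\subset\field[[x,y]]$ has $m_1=a$ and $m_2=2a$, whereas
its ideal of leading forms has minimal shifts $a$ and $a+1$.
\end{remark}

For large $t$ the resolution drops out of (\ref{family}). Let $s(d,i)$ be the
coefficient of $T^i$ in $T(T+1)\cdots(T+d-1)$. Mixed multiplicities are defined
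by (\ref{bhatt}) in any Noetherian local ring. The next statement is the
conjecture of Ananthnarayan and Validashti recorded as
\cite[Conjecture~2.4]{HSV}. Keeping only the term $i=d$ gives Lech's inequality.

\begin{corollary}\label{stirling}
Let $A$ be a Noetherian local ring of dimension $d\ge1$, and let $I$ be primary
to its maximal ideal. Then
$$
\sum_{i=1}^ds(d,i)\,e_i(I)\le d!\,e(A)\,\ell(A/I).
$$
\end{corollary}
\begin{proof}
If $A$ is regular, take $N=A/I$ and $t\gg0$ in (\ref{family}). Then $I+\m^t=I$
and $r_i=i-1$. The general case follows from \cite[Theorem~3.1]{HSV}. That
theorem states that if an inequality $\sum_in_ie_i(I)\le d!\,\ell(A/I)$, with
fixed $n_i\ge0$, holds for all such ideals in all regular local rings of
dimension $d$, then it holds in all Noetherian local rings of dimension $d$ once
the right side is multiplied by $e(A)$.
\end{proof}

By \cite[Theorem~7.3]{HSV}, Corollary~\ref{stirling} also implies
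\cite[Conjecture~7.1]{HSV}, on the number of generators of an integrally closed
ideal.

Now let $\Delta$ be a $(d-1)$-dimensional CM simplicial complex on $n>d$
vertices, with face ideal $I_\Delta$. The multiplicity of its face ring is the
number of facets $f_{d-1}$, and the codimension is $c=n-d$. Localizing at the
origin, we obtain from (\ref{family}) a lower bound on $f_{d-1}$ for each
$t\ge m_1$.

For comparison, let $q_j$ be the largest $q$ such that the $j$-skeleton of
$\Delta$ stays CM of dimension $j$ whenever fewer than $q$ vertices are deleted.
Novik and Swartz \cite{NS} showed that the numbers $n-q_j+1$ are exactly the
elements of $\{1,\ldots,n\}$ that are not minimal shifts, and that
$f_{d-1}\ge q_0\cdots q_{d-1}/d!$.

\begin{example}\label{face}
Let $n>d\ge2$. Let the facets of $\Delta$ be all $d$-subsets of
$\{1,\ldots,n-1\}$ together with $\{1,\ldots,d-1,n\}$. This complex is shellable,
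and $f_{d-1}=\binom{n-1}d+1$. The vertex $n$ and any $i\ge1$ of the vertices
$d,\ldots,n-1$ induce a disconnected subcomplex. So $m_i=i+1$ by Hochster's
formula, and $(q_0,\ldots,q_{d-1})=(n,d-1,\ldots,1)$. Theorem~\ref{graded} gives
$f_{d-1}\ge n-d+1$, and the connectivity bound gives $f_{d-1}\ge n/d$.

Take $t=d+1$ in (\ref{family}). Then $r_i=i-1$ and
$I_\Delta+\m^t=x_n(x_d,\ldots,x_{n-1})+\m^{d+1}$. On a general linear subspace of
dimension $i\le c$, this ideal becomes $y_1\m+\m^{d+1}$ in suitable coordinates.
Its multiplicity is $i!$ times the volume below its Newton polyhedron, so
$$
e_i=1+i\int_0^1(d+1-d\xi)^{i-1}\,\mathrm d\xi=1+\frac{(d+1)^i-1}{d}.
$$
Since $\sum_is(c,i)(d+1)^i=c!\binom nd$ and $\sum_is(c,i)=c!$, we get
$$
f_{d-1}\ge1+\frac1d\left(\binom nd-1\right).
$$
For fixed $d$ this has the true order $n^d$, while the two earlier bounds are
linear in $n$.
\end{example}

\section{Equality and upper bounds}
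In the graded case, equality in the lower bound forces a pure resolution
\cite{BS08,ES}. We prove a local analogue, in which each matrix $\partial_i$ is
assigned a single order. We do not know whether the analogue holds for the
possibly larger numbers $m_i$. As in \cite{OAI}, the argument concentrates
hypercohomology in one degree.

\begin{theorem}\label{equality}
Let $N$ be a CM module of codimension $c$ over a regular local ring. Suppose the
entries of $\partial_i$ lie in $\m^{a_i}$ with $a_i\ge1$, and put
$d_i=a_1+\cdots+a_i$. Then $e(N)\ge\beta_0\,d_1\cdots d_c/c!$. Equality holds if
and only if $\gr_\m N$ has a pure resolution over $\gr_\m R$ with shifts
$0=d_0,d_1,\ldots,d_c$.
\end{theorem}
\begin{proof}
The inequality follows from Corollary~\ref{threshold}, since $m_i\ge d_i$. The
``if'' part is the multiplicity formula for pure resolutions \cite{HM,BS08}.

Assume equality. Let $F^*$ be the graded complex whose $i$-th matrix consists of
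the degree $a_i$ parts of the entries of $\partial_i$. It is the associated
graded complex of a filtration of $F$, so it resolves $\gr_\m N$ as soon as it is
acyclic. Acyclicity can be checked modulo independent linear forms. So, as in the
proof of Theorem~\ref{main}, we may assume $n=c$.

Let $\cG$ be the complex on $Y$ with $F_i\otimes\cO_Y(-d_i)$ in degree $-i$, for
$0\le i\le c$. Put $\cV=\cV_{(d_1,\ldots,d_c)}$ and $\cH=\cG\otimes\cV(-1)$.
Away from $\n$, the hypercohomology of $\cH$ is $N\otimes\cV$ in degree $0$. So
the cone of multiplication by $z$ on $\cH$ has Euler characteristic
$c!\,\ell(N)$. This multiplication factors as
$\cH\xrightarrow{X_0}\cH(1)\subset\cH$, and
$\chi(\cH|_E)=\beta_0d_1\cdots d_c$ by Lemma~\ref{bundles}. Hence
\begin{equation}\label{defect}
\chi(Y_0,\cG\otimes\cV)=c!\,\ell(N)-\beta_0d_1\cdots d_c=0 .
\end{equation}

For $b\in\ZZ^{c-1}$ let $\cE'_b$ be the bundle of Section~2 on the hyperplane
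$\PP^{c-1}=\{X_0=0\}$. Put $\cG_b=\cG|_{Y_0}\otimes\cE'_b$. This complex is exact
off $E$. Filtering along the factors of $X_0=s_1\cdots s_c$ shows that
$\cG\otimes\cV|_{Y_0}$ has a filtration with quotients $\cG_b$, where
\begin{equation}\label{points}
b=(d_1,\ldots,d_{h-1},\,d_{h+1}-1,\ldots,d_c-1),\qquad 1\le h\le c.
\end{equation}
These points are interior to the box $C=\prod_{h=1}^{c-1}[d_{h-1}-1,\,d_{h+1}]$.

We claim that for $b\in C$ the complex $\cG_b$ has hypercohomology only in degree
$0$. The terms of $\cG_b(j)/\cG_b(j+1)$ are sums of bundles $\cE'_b(j-d_i)$ on
$\PP^{c-1}_\field$. If $j\ge0$, then $b_h+j-d_i\ge-1$ for $h>i$. By
Lemma~\ref{bundles} the quotient then has no hypercohomology in positive degrees.
Descending induction from $j\gg0$ gives $\HH^{>0}(\cG_b)=0$. If $j<0$, then
$b_h+j-d_i<0$ for $h<i$, so the quotient has no hypercohomology below degree
$-1$. Thus $\HH^{<0}(\cG_b)$ injects into $\HH^{<0}(Y_0-E,\cG_b)=0$. This proves
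the claim.

In particular $\chi(\cG_b)\ge0$ on $C$. The exact sequences
$0\to\cO(-1)\to\cO^2\to\cO(1)\to0$ on the factors $\PP^1$ show that
$\chi(\cG_b)$ is an affine function of each $b_h$. By (\ref{defect}) it vanishes
at the interior points (\ref{points}), so it vanishes on all of $C$. Hence
$\cG_b$ has no hypercohomology for $b\in C$. The same exact sequences extend this
to all $b\in\ZZ^{c-1}$.

Taking $b=(j,\ldots,j)$ with $j\gg0$ shows that $\cG|_{Y_0}$ is exact. A bounded
exact complex of vector bundles stays exact on restriction, so $\cG$ is exact on
$\PP^{c-1}_\field$. Therefore $F^*$ has homology of finite length. Since it has
length $c$, it is acyclic by the acyclicity lemma of Peskine and Szpiro.
\end{proof}

We finish with the upper bound, where degrees take the place of orders. The
proof is a direct adaptation of the pairing of \cite{ES}. For a finitely
generated $S$-module $N$ of codimension $c$, define
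$\deg N=\sum_{\mathfrak p}\ell(N_{\mathfrak p})\deg V(\mathfrak p)$. The sum runs
over the primes of height $c$, and $\deg V(\mathfrak p)$ is the degree of the
projective closure.

\begin{theorem}\label{upper}
Let $N$ be a finitely generated $S$-module of codimension $c\ge1$, not
necessarily graded or CM. Let $F$ be a finite free resolution of $N$ by matrices
with no zero column. Let $M_i$ be the greatest degree of the value of a path of
length at most $i$. Then
$$
\deg N\le(\rank F_0)\,M_1\cdots M_c/c! .
$$
\end{theorem}
\begin{proof}
For a basis element $u$, let $W(u)$ be the greatest degree of the value of a path
ending at $u$, with $W=0$ on $F_0$. The coefficient of $u$ in $\partial v$ has
degree at most $W(v)-W(u)$.

We may assume that $\field$ is algebraically closed. The restriction of $F$ to a
general affine subspace $\mathbb A^c$ resolves a module $\bar N$ of length
$\deg N$. Homogenize the restricted matrices to get a complex on $\PP^c$ with
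$\bigoplus_{u\in F_i}\cO(-W(u))$ in degree $-i$. Let $\cF$ be its tensor product
with $\cE=\cE_{(M_1-1,\ldots,M_c-1)}$.

For $u\in F_i$ with $1\le i\le c$ we have $M_h-1-W(u)\ge-1$ for all $h\ge i$.
So $H^i(\cE(-W(u)))=0$ by Lemma~\ref{bundles}, and the same holds trivially for
$i>c$. Only $F_0$ contributes to $\HH^0$, and therefore
$$
\dim\HH^0(\PP^c,\cF)\le(\rank F_0)\,M_1\cdots M_c .
$$
On the other hand, cover $\PP^c$ by $\mathbb A^c$ and the complement of the
finite support of $\bar N$. The complex $\cF$ is exact on the intersection. By
the Mayer--Vietoris sequence, $\HH^0(\PP^c,\cF)$ has the direct summand
$\HH^0(\mathbb A^c,\cF)=\bar N\otimes\cE$, whose dimension is $c!\deg N$.
\end{proof}

For the minimal graded resolution of $S/I$, the first $c$ maximal shifts increase
and so agree with the numbers $M_i$ above. Thus Theorem~\ref{upper} contains the
upper bound of Theorem~\ref{graded}. It does not improve that bound for
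homogeneous ideals.

\end{document}
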